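\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[headings]{fullpage}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{coroA}{Corollary A}
\newtheorem*{coroB}{Corollary B}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathfrak{m}}
\newcommand{\Inv}{\mathrm{U}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Log}{\mathrm{L}}
\newcommand{\dcroc}[1]{[\![ #1 ]\!]}
\newcommand{\dpar}[1]{(\!( #1 )\!)}
\newcommand{\wideg}{\operatorname{wideg}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Commuting power series and integrality of formal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Berger's theorem that certain commuting $p$-adic power series are endomorphisms of a formal group. The proof is by reduction to characteristic $p$, and needs nothing beyond the Weierstrass preparation theorem. It works over every finite extension of $\Qp$, and with a single invertible series.
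\end{abstract}

\maketitle

\section*{Introduction}

Fix a finite extension $K$ of $\Qp$, with ring of integers $\OO_K$, maximal ideal $\MM_K = (\pi)$ and residue field $k$. Following Lubin \cite{L94}, we call a series $g(X) \in X \cdot \OO_K\dcroc{X}$ \emph{invertible} or \emph{noninvertible} according to whether or not $g'(0)$ is a unit, and \emph{stable} when $g'(0)$ is nonzero and is not a root of unity. Lubin observed (page 341 of ibid.) that when an invertible series commutes with a noninvertible one, a formal group seems to be responsible. Berger proved a precise form of this observation for series whose iterates have simple roots (theorem A of \cite{B19}). In this note we give a simpler proof of Berger's theorem, which also yields the following stronger statement. We write $\Inv_f$ for the group of invertible series that commute with $f$ under composition.

\begin{theoA}
Let $f(X) \in X \cdot \OO_K\dcroc{X}$ be stable and noninvertible. Assume that
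\begin{enumerate}
\item $f \not\equiv 0 \bmod{\MM_K}$, and $f^{\circ n}$ has only simple roots for every $n \geq 1$;
\item $\Inv_f$ contains a stable series.
\end{enumerate}
Then $f$ and all the elements of $\Inv_f$ are endomorphisms of one formal group $S$ over $\OO_K$.
\end{theoA}

Berger's theorem is the case $e(K/\Qp) \leq p-1$ of the following corollary.

\begin{coroA}
The conclusion of theorem A holds if, in place of (2), we assume that $K$ has a subfield $F$ for which $f'(0) \in \MM_F$ and $\{ u'(0),\ u \in \Inv_f \} \cap \OO_F^\times$ is open in $\OO_F^\times$.
\end{coroA}

Through the change of variables of \S 3 of \cite{B19}, theorem A also applies to some series with multiple roots. This extends corollary B of ibid.\ from $\Qp$ to every $K$.

\begin{coroB}
Let $f(X) \in X \cdot \OO_K\dcroc{X}$ be stable and noninvertible, with $f \not\equiv 0 \bmod{\MM_K}$, and let $m \geq 2$. Assume that every nonzero root of every $f^{\circ n}$ has multiplicity $m$, and that $\Inv_f$ contains a stable series. Then there are a finite unramified extension $E/K$ and a formal group $S$ over $\OO_E$ such that, for each $g \in \{f\} \cup \Inv_f$, we have $g(X^m) = g_0(X)^m$ for some $g_0 \in \End(S)$.
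\end{coroB}

Lubin's logarithm provides a formal group $S(X,Y) = \sum_j s_j(X) Y^j$ over $K$, and the content of theorem A is that the $s_j$ are integral. Li bounded their denominators in \cite{Li96}. Berger removes these denominators by induction on $j$, using the series $S(X,f^{\circ n}(X))$, which are integral for large $n$ by his openness hypothesis. His argument relies on Lubin's structure theorem for $f \bmod \MM_K$, on Newton polygons, on convergence estimates in closed disks (this is where $e(K/\Qp) \leq p-1$ is needed), and on a limit as $n \to +\infty$.

We keep the induction on $j$ and replace these tools with one remark. Take a stable $u \in \Inv_f$ with $u'(0) \equiv 1 \bmod \MM_K$. If $s_j$ is the first coefficient that is not integral, then clearing the denominator of $s_j/s_1$ and reducing modulo $\MM_K$ gives a nonconstant element of $k\dcroc{X}$ that is fixed by $u$. This is impossible, because $u$ has infinite order modulo $\MM_K$.

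Other cases of theorem A were known. Families of Lubin--Tate type are studied in \cite{HL} and \cite{B17}, and it is reported in \cite{B19} that Specter removed the bound on $e(K/\Qp)$ from Berger's theorem when $f'(0)$ is a uniformizer of $\OO_K$. The case where $f$ has Weierstrass degree $p$, $f'(0)$ is a uniformizer of $\Zp$ and $u'(0) \in \Zp^\times$ was settled using $p$-adic Hodge theory, by Specter \cite{JS} for $K = \Qp$ and by Debaisieux \cite{D26a,D26b} for general $K$. Theorem A proves ``Lubin's conjecture'', as formulated on page 131 of \cite{GS05}, for every $K$ and every $f \not\equiv 0 \bmod \MM_K$. In this generality, the conjecture is listed as open in \cite{D26b}.

In \S\ref{comm} we reprove three known facts about commuting series. Theorem A and corollary A are proved in \S\ref{integ}, and corollary B in \S\ref{mult}.

\section{Commuting power series}
\label{comm}

Roots are always taken in the open unit disk $\MM_{\Cp}$. If $g \in \OO_K\dcroc{X}$, we write $\bar{g}$ for its image in $k\dcroc{X}$ and $\wideg(g)$ for the $X$-adic valuation of $\bar{g}$. The Weierstrass preparation theorem says that a nonzero $g \in \OO_K\dcroc{X}$ is the product of a power of $\pi$, a distinguished polynomial and a unit of $\OO_K\dcroc{X}$. In particular $g$ has finitely many roots, and if it has none, then $g/g(0) \in 1 + X \cdot \OO_K\dcroc{X}$.

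In this section, $f$ is a stable noninvertible series with $\bar{f} \neq 0$, and $u \in \Inv_f$ is stable. All that we use of the stability of $u$ is that $u^{\circ r}(X) \neq X$ for every $r \geq 1$. Let $\lambda = f'(0)$.

The three lemmas below go back to Lubin \cite{L94} (the first one is corollary 3.2.1 of ibid.), except for the integrality of $\Log'$, which is found in \cite{Li96} and in lemma 2.2 of \cite{B19}.

\begin{lemm}
\label{crit}
Each root of $f'$ is a root of some iterate of $f$. If the iterates of $f$ have only simple roots, then $f'/\lambda \in 1 + X \cdot \OO_K\dcroc{X}$.
\end{lemm}

\begin{proof}
We have $(f' \circ u) \cdot u' = (u' \circ f) \cdot f'$ and $u'$ is a unit, so the bijection $u$ of $\MM_{\Cp}$ permutes the finitely many roots of $f'$. A root $z$ of $f'$ is therefore fixed by $u^{\circ r}$ for some $r \geq 1$. The points $f^{\circ n}(z)$ are then all roots of the nonzero series $u^{\circ r}(X) - X$, so they form a finite set. Since $|f(x)|_p < |x|_p$ for $x \neq 0$, we get $f^{\circ n}(z) = 0$ for some $n \geq 1$.

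By the chain rule, $z$ is a multiple root of $f^{\circ n}$. If there are no such multiple roots, then $f'$ has no root, which gives the second assertion.
\end{proof}

For the rest of this section, assume that the iterates of $f$ have only simple roots.

\begin{lemm}
\label{log}
There is a series $\Log(X) \in X + X^2 \cdot K\dcroc{X}$ such that $\Log' \in \OO_K\dcroc{X}$, and such that $\Log \circ g = g'(0) \cdot \Log$ for every $g(X) \in X \cdot \OO_K\dcroc{X}$ that commutes with $f$.
\end{lemm}

\begin{proof}
We have $f^{\circ n}(X) \in X \cdot (\pi,X)^n$. By lemma \ref{crit}, the product
\[ P(X) = \prod_{n \geq 0} \frac{f'(f^{\circ n}(X))}{\lambda} \]
converges $(\pi,X)$-adically in $1 + X \cdot \OO_K\dcroc{X}$. It satisfies $(P \circ f) \cdot f' = \lambda P$, so its primitive $\Log$ with $\Log(0)=0$ satisfies $\Log \circ f = \lambda \Log$. If $g$ commutes with $f$, then $H = \Log \circ g - g'(0) \cdot \Log$ lies in $X^2 \cdot K\dcroc{X}$ and $H \circ f = \lambda H$. If $H$ were nonzero, of order $d \geq 2$, the terms of degree $d$ would give $\lambda^d = \lambda$, whereas $0 < |\lambda|_p < 1$. Hence $H=0$.
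\end{proof}

\begin{lemm}
\label{order}
The series $\bar{u}$ has infinite order under composition.
\end{lemm}

\begin{proof}
Otherwise $u^{\circ r}(X) = X + \pi^n t(X)$ with $r,n \geq 1$, $t \in \OO_K\dcroc{X}$ and $\bar{t} \neq 0$. Since $\pi$ divides $f'$ by lemma \ref{crit}, Taylor's formula gives
\[ f + \pi^n \cdot (t \circ f) = u^{\circ r} \circ f = f(X + \pi^n t) \equiv f \bmod{\pi^{n+1}}. \]
Hence $\bar{t} \circ \bar{f} = 0$, which is absurd as $\bar{t}$ and $\bar{f}$ are both nonzero.
\end{proof}

\section{Integrality}
\label{integ}

The main step is the following criterion, in which $f$ no longer appears. As in the lemma of Lubin and Tate \cite{LT}, we compare the two sides of $u(S(X,Y)) = S(u(X),u(Y))$ one degree at a time, but here the degree is taken in $Y$ alone.

\begin{theo}
\label{main}
Let $\Log(X) \in X + X^2 \cdot K\dcroc{X}$ be such that $\Log' \in \OO_K\dcroc{X}$. Assume that there is an invertible series $u(X) \in X \cdot \OO_K\dcroc{X}$ such that $\Log \circ u = u'(0) \cdot \Log$ and such that $\bar{u}$ has infinite order. Then $S(X,Y) = \Log^{\circ -1}(\Log(X) + \Log(Y))$ belongs to $\OO_K\dcroc{X,Y}$.
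\end{theo}

\begin{proof}
After replacing $u$ with an iterate, we may assume that $a = u'(0)$ is $\equiv 1 \bmod \pi$. Expand $S$ as $\sum_{j \geq 0} s_j(X) Y^j$, with $s_j \in K\dcroc{X}$. We have
\begin{align}
\Log'(X) \cdot \partial_Y S(X,Y) & = \Log'(Y) \cdot \partial_X S(X,Y), \label{diff} \\
u(S(X,Y)) & = S(u(X),u(Y)). \label{endo}
\end{align}
Indeed, both sides of \eqref{diff} equal $\Log'(X) \Log'(Y) / \Log'(S(X,Y))$, and $\Log$ sends both sides of \eqref{endo} to $a \Log(X) + a \Log(Y)$. Since $\Log'$ is a unit of $\OO_K\dcroc{X}$, the series $s_0 = X$ and $s_1 = 1/\Log'$ are integral. Take $j \geq 2$, assume that $s_0,\ldots,s_{j-1} \in \OO_K\dcroc{X}$, and let $w = \Log' \cdot s_j$. It is enough to show that $w \in \OO_K\dcroc{X}$. We first check that
\begin{equation}
\label{three}
w(0) = 0, \qquad j \cdot w \in \OO_K\dcroc{X}, \qquad w - a^{j-1} \cdot (w \circ u) \in \OO_K\dcroc{X}.
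\end{equation}

The first property holds because $S(0,Y) = Y$ and $j \geq 2$. For the second, take the coefficient of $Y^{j-1}$ in \eqref{diff}: it is $j \cdot w$ on the left, and an $\OO_K$-linear combination of $s_0',\ldots,s_{j-1}'$ on the right. For the third, let $T = \sum_{i<j} s_i(X) Y^i$. Modulo $Y^{j+1}$, equation \eqref{endo} reads
\[ u(T(X,Y)) + u'(X) s_j(X) Y^j \equiv T(u(X),u(Y)) + a^j s_j(u(X)) Y^j. \]
As $T$ and $u$ are integral, so is $u' \cdot s_j - a^j \cdot (s_j \circ u)$. We multiply this by the integral series $a^{-1} \cdot (\Log' \circ u)$, and use $(\Log' \circ u) \cdot u' = a \Log'$, to get the third property.

Suppose that $w \notin \OO_K\dcroc{X}$. Since $j \cdot w$ is integral, there is an $n \geq 1$ such that $\pi^n w$ is integral with nonzero reduction $h \in k\dcroc{X}$. By \eqref{three}, we have $h(0) = 0$ and $h \circ \bar{u} = h$. The field $k\dpar{X}$ is a finite extension of $k\dpar{h}$, with basis $1,X,\ldots,X^{d-1}$ where $d \geq 1$ is the order of vanishing of $h$. The substitution $X \mapsto \bar{u}(X)$ is an automorphism of this finite extension, so it has finite order, contrary to our assumption.
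\end{proof}

We can now prove theorem A. Choose a stable $u \in \Inv_f$, and let $\Log$ be given by lemma \ref{log}. By lemma \ref{order} and theorem \ref{main}, the formal group law $S = \Log^{\circ -1}(\Log(X) + \Log(Y))$ is defined over $\OO_K$. If $g = f$ or $g \in \Inv_f$, then $\Log \circ g = g'(0) \cdot \Log$, so that $g(S(X,Y)) = S(g(X),g(Y))$ and $g \in \End(S)$.

Corollary A follows, since an open subgroup of $\OO_F^\times$ contains $1+p^n$ for large $n$, and an element $u$ of $\Inv_f$ with $u'(0) = 1+p^n$ is stable.

\section{Multiple roots}
\label{mult}

It remains to prove corollary B, by the method of \S 3 of \cite{B19}. Let $q = \wideg(f) \geq 2$. By Weierstrass preparation, $f(X) = X \cdot Q(X)^m \cdot v(X)$, where $v$ is a unit of $\OO_K\dcroc{X}$ and $Q \in \OO_K[X]$ is distinguished of degree $(q-1)/m$, with simple roots.

We first show that $p \nmid m$. Let $z$ be a root of $f'$, so that $z \neq 0$ and, by lemma \ref{crit}, $f^{\circ n}(z) = 0$ for some $n$. If $f(z)$ were nonzero, it would be a root of $f^{\circ (n-1)}$ of multiplicity $m$, and $z$ would be a root of $f^{\circ n}$ of multiplicity at least $2m$. Hence $Q(z)=0$, and $f'$ has $(m-1) \deg Q < q-1$ roots, counted with multiplicity. If $p$ did not divide $q$, we would have $\wideg(f') = q-1$, and $f'$ would have $q-1$ roots. Thus $p$ divides $q$, and so does not divide $m$.

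Let $E/K$ be a finite unramified extension whose residue field contains the $m$-th roots of all elements of $k$. By Hensel's lemma, each unit of $\OO_K\dcroc{X}$ is an $m$-th power in $\OO_E\dcroc{X}$. For each $g \in \{f\} \cup \Inv_f$, we can therefore choose $g_0(X) \in X \cdot \OO_E\dcroc{X}$ with $g(X^m) = g_0(X)^m$. The series $f_0 \circ g_0$ and $g_0 \circ f_0$ have the same $m$-th power and the same nonzero linear term, so they are equal. Since $g_0'(0)^m = g'(0)$, the series $f_0$ is stable and noninvertible, while for $u \in \Inv_f$ the series $u_0$ is invertible, and is stable if $u$ is. Finally $\bar{f}_0 \neq 0$, and every root of $f_0^{\circ n}(X)^m = f^{\circ n}(X^m)$, including $0$, has multiplicity $m$, so that $f_0^{\circ n}$ has only simple roots. Theorem A, applied to $f_0$ over $E$, gives corollary B.

\end{document}
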